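# The chiral formality conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Poisson vertex algebra, freely generated by six fields of positive conformal weight, that has no deformation quantization. This disproves Tamarkin's formality conjecture for chiral algebras (ICM 2002). We also construct an ordinary polynomial Poisson structure on affine space whose arc space has no quantization. Both obstructions come from two anomalies that a single invariant pairing would have to cancel at once.

## 1. Introduction

Kontsevich's formality theorem implies that every Poisson structure on affine space can be quantized [Ko]. Beilinson and Drinfeld [BD] and Li [Li04] posed the corresponding problem for coisson algebras, or Poisson vertex algebras (PVAs). Tamarkin [Ta, Conjecture 4.1] proposed the following analogue of Kontsevich's theorem. Let $K$ be a free $\mathcal D_X$-module on a smooth affine curve $X$, and let $SK$ be the free commutative chiral algebra on $K$.

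**Conjecture (Tamarkin).** The pro-$*$-Lie algebra $\mathbf{def}_{SK}$ controlling deformations of $SK$ is perfectly quasi-isomorphic to its cohomology.

### Previous results

The known obstructions for smooth targets are global. Chiral differential operators on a variety $M$ are obstructed by $ch_2(\Omega^1_M)$ [GMS, Br]. Chebotarov [Ch] showed that vertex extensions of a transitive Lie algebroid $\mathcal L$ with an invariant pairing are obstructed by
$$ch_2(\Omega^1_M)-\tfrac12p_1(\mathcal L,\langle\,,\rangle).\tag{1}$$
Butson and Nair [BN] developed a general obstruction theory and placed the obstructions for an affine symplectic variety in $H^4_{dR}$. All these classes vanish on affine space, and [BN, §1.1] expresses the hope that chiral formality holds.

Khan and Zeng [KZ] proposed a three-dimensional Poisson sigma model as a route to quantizing freely generated PVAs. This was carried out for affine, Virasoro and principal $W$-algebras in [GWB]. I know of no earlier example of a freely generated PVA without a quantization.

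### New results

Fix $c\in\mathbb C$ and $n\ge6$. Let $\mathcal W_n$ be the algebra of differential polynomials in the following generators.

| generator | $e,h,f$ | $a$ | $b$ | $T$ | $v_1,\dots,v_{n-6}$ |
|---|---|---|---|---|---|
| weight $\Delta$ | $1$ | $5/4$ | $7/4$ | $2$ | $3$ |

Here $e,h,f$ is the standard basis of $\mathfrak{sl}_2$. Up to skew-symmetry, the nonzero brackets of generators are
$$\begin{aligned}
\{T_\lambda T\}&=(\partial+2\lambda)T+\tfrac c{12}\lambda^3, &\{T_\lambda g\}&=(\partial+\Delta_g\lambda)g\quad(g\ne T),\\
\{u_\lambda v\}&=[u,v]\quad(u,v\in\mathfrak{sl}_2), &\{a_\lambda b\}&=\tfrac12h^2+2ef .
\end{aligned}$$

**Theorem 1.** $\mathcal W_n$ is a PVA and has no quantization. Neither does $\mathcal W_n\otimes\mathbb C[[t]]$, where $\mathbb C[[t]]$ is central and $\partial$ acts on it as $d/dt$.

**Theorem 2.** Let $X$ be a smooth affine complex curve with an étale coordinate, for example $\mathbb A^1$. Tamarkin's conjecture is false for every free $\mathcal D_X$-module $K$ of finite rank at least $6$.

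For an affine Poisson variety $Y$, the arc algebra $\mathcal O(J_\infty Y)$ is a PVA with $\{F_\lambda G\}=\{F,G\}$ for $F,G\in\mathcal O(Y)$ [Ar12]. Quantization fails even in this class.

**Theorem 3.** There is an explicit Poisson structure of degree three on $Y=\mathbb A^{17}$ such that $\mathcal O(J_\infty Y)$ has no quantization. Thus $Y$ has no chiral quantization in the sense of [BN]. It also has no strict chiral quantization in the sense of [Ar18].

The quantizations excluded here are arbitrary: they need not preserve any grading or symmetry. I do not claim that $6$ and $17$ are minimal.

### The idea

Chebotarov obtains (1) by writing a vertex algebroid as the Baer sum of a fixed quantum part and a classical part that carries the pairing. The anomaly is therefore an affine-linear function of the pairing, and a suitable pairing may cancel it. On $\mathbb P^1$ his construction gives $\widehat{\mathfrak{sl}}_2$ at level $k=\frac12\langle\lambda^*,\lambda^*\rangle-2$.

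Our obstructions to quantization are also anomalies that are affine-linear in a pairing. An invariant pairing on $\mathfrak{sl}_2$ is a single parameter $k$, so it cannot cancel two anomalies with different zeros. We build two such anomalies into one classical bracket:

- In Theorem 1 they are $k+2$ and $k$. At $k=-2$ the Casimir becomes central, but it transforms as a projective connection rather than a quadratic differential [Fr]. In the formulas of [Ch] it is $\frac12(\lambda^*)^2-\partial\lambda^*$.
- In Theorem 3 they are $k+\frac52$ and $k+4$.

The main work is to show that no other quantum correction can help. The loop expansions in [GRW, GKW] suggested looking for an obstruction at two loops, but they are not used in the proofs.

## 2. Preliminaries

Put $\mathbb K=\mathbb C[[\hbar]]$. A *quantization* of a PVA $\mathcal V$ is a topologically free $\mathbb K$-module $V$ with compatible $\mathbb K$-linear vertex algebra structures on all $V/\hbar^NV$, subject to two conditions:

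- $V/\hbar V=\mathcal V$ as a commutative vertex algebra.
- The products $u_{[m]}v:=\hbar^{-1}u_{(m)}v$, for $m\ge0$, reduce to the Poisson products of $\mathcal V$.

Write $[u_\lambda v]=\sum_{m\ge0}\frac{\lambda^m}{m!}u_{[m]}v$. We use sesquilinearity and the standard identities
$$[u_{[m]},v_{(l)}]=\sum_{j\ge0}\binom mj(u_{[j]}v)_{(m+l-j)},\tag{2}$$
$$u_{[m]}v=\sum_{j\ge0}\frac{(-1)^{m+j+1}}{j!}\,\partial^j(v_{[m+j]}u),\tag{3}$$
$$[u_\lambda[v_\mu w]]=[[u_\lambda v]_{\lambda+\mu}w]+[v_\mu[u_\lambda w]].\tag{4}$$
Infinite sums converge $\hbar$-adically. Both $\partial$ and $u_{[0]}$ are derivations of all products, and they commute.

**Lemma 4.** Let $L$ be a $\mathbb K$-linear operator on $V$ whose reduction is diagonalizable, with eigenspaces $\mathcal V_\alpha$. Suppose that, for some $\epsilon\in\{0,1\}$,
$$L(u_{(l)}v)=(Lu)_{(l)}v+u_{(l)}Lv-\epsilon(l+1)u_{(l)}v .$$
Then $V$ is a completed direct sum of $L$-stable topologically free submodules $V_\alpha$, with $V_\alpha/\hbar V_\alpha=\mathcal V_\alpha$ and
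$$(V_\alpha)_{(l)}V_\beta\subset V_{\alpha+\beta-\epsilon(l+1)}.$$
The same inclusion holds for the products $[l]$.

*Proof.* The $\mathbb C[L]$-module $V/\hbar^N$ is an iterated extension of torsion modules, so it is the direct sum of its generalized eigenspaces. These are direct summands of a free $\mathbb K/\hbar^N$-module, hence free, and they reduce to the $\mathcal V_\alpha$. The hypothesis gives the rule for products. Pass to the limit over $N$. ∎

Put $(u|v)=\operatorname{tr}(uv)$ on $\mathfrak{sl}_2$. Suppose that elements $e,h,f$ satisfy
$$[u_\lambda v]=[u,v]+\hbar k\lambda(u|v).\tag{5}$$
The Sugawara element
$$S=\tfrac12h_{(-1)}h+e_{(-1)}f+f_{(-1)}e$$
is invariant under the zero modes of $\mathfrak{sl}_2$. By (2), $h_{[1]}$ sends its three summands to $2\hbar kh$, $2\hbar h$ and $2\hbar h$. Hence
$$h_{[1]}S=2\hbar(k+2)h.\tag{6}$$

## 3. Proof of Theorem 1

It suffices to check the Jacobi identity on generators [BDK]. Triples without $T$ satisfy it because $\frac12h^2+2ef$ is a Casimir. Triples with at least two copies of $T$ give the usual identities for the Virasoro algebra and its primary fields. For $g,g'\neq T$, the bracket $F=\{g_\mu g'\}$ contains no derivatives and has weight $\Delta_g+\Delta_{g'}-1$. Therefore
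$$\{T_\lambda F\}-\{g_\mu\{T_\lambda g'\}\}=((\Delta_g-1)\lambda-\mu)F=\{\{T_\lambda g\}_{\lambda+\mu}g'\}.$$
So $\mathcal W_n$ is a PVA.

A quantization of $\mathcal W_n$ gives one of $\mathcal W_n\otimes\mathbb C[[t]]$ by completed tensor product. Suppose, then, that $A$ quantizes the latter.

### Step 1. Making translation inner

Choose a lift $\tau\in A$ of $T$, and put $D=\partial-\tau_{[0]}$. This derivation reduces to $1\otimes d/dt$, which is surjective with kernel $\mathcal W_n$. By successive approximation, $D$ is surjective on $A$, and every element of $\mathcal W_n$ lifts to $\ker D$. The kernel is closed and saturated, so $V:=\ker D$ is a quantization of $\mathcal W_n$.

By (3), we have $\tau_{[0]}\tau=\partial\eta$, where
$$\eta=\frac12\sum_{j\ge1}\frac{(-\partial)^{j-1}}{j!}\,\tau_{[j]}\tau\equiv T\pmod\hbar .$$
Thus $D\tau=\partial(\tau-\eta)$ with $\tau-\eta\in\hbar A$. Choose $\xi\in\hbar A$ with $D\xi=\tau-\eta$, and put $\widehat T=\tau-\partial\xi$. Then $\widehat T$ lies in $V$ and lifts $T$. Moreover, $\widehat T_{[0]}=\tau_{[0]}=\partial$ on $V$.

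### Step 2. The grading

By (2), the operator $\widehat T_{[1]}$ satisfies Lemma 4 with $\epsilon=1$. We obtain weight spaces $V_\Delta$ lifting those of $\mathcal W_n$.

The operators $\widehat T_{[0]}$ and $\widehat T_{[1]}$ have degrees $1$ and $0$. Replacing $\widehat T$ by its component in $V_2$ therefore changes neither operator. After this replacement, $L_m:=\widehat T_{[m+1]}$ has degree $-m$ for all $m\geq-1$.

The only weights $\Delta\le2$ that occur are $0,1,\frac54,\frac74,2$. We have $V_0=\mathbb K\mathbf 1$, and we choose lifts $a,b$ with $V_{5/4}=\mathbb Ka$ and $V_{7/4}=\mathbb Kb$.

The vertex algebroid $V_1$ is a Lie algebra under $[0]$, with invariant pairing $[1]$. It is a formal deformation of $\mathfrak{sl}_2$, hence is $\mathfrak{sl}_2\otimes\mathbb K$ by Whitehead's lemma. The pairing vanishes modulo $\hbar$. We may therefore choose lifts $e,h,f$ satisfying (5) for some $k\in\mathbb K$.

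### Step 3. The bracket of $a$ and $b$

The Lie algebra $\mathfrak{sl}_2$ acts trivially on the rank-one modules $\mathbb Ka$ and $\mathbb Kb$. Together with the list of weights, this gives
$$u_{[m]}a=u_{[m]}b=a_{[m]}a=0\quad(u\in\mathfrak{sl}_2,\ m\ge0),$$
$$L_ma=L_mb=0\quad(m\ge1).$$
Also $L_0a=\alpha a$, with $\alpha\equiv\frac54\pmod\hbar$.

Put $A_l=a_{[l]}b\in V_{2-l}$. By (2), every $u_{[m]}$ with $u\in\mathfrak{sl}_2$ kills $A_l$. In particular $A_1=0$, since $V_1$ has no nonzero invariants. Formula (2) also gives
$$L_mA_l=\big((m+1)\alpha-(m+l+1)\big)A_{m+l}\qquad(m\ge1).$$
Taking $m=l=1$ gives $(2\alpha-3)A_2=0$, so $A_2=0$. Taking $m=2$, $l=0$, we conclude that
$$h_{[1]}A_0=0,\qquad L_2A_0=0.\tag{7}$$

Write $V_2=\mathbb K\widehat T\oplus C$, where $C$ is spanned by $\partial u$ and $u_{(-1)}v+v_{(-1)}u$ for $u,v\in\mathfrak{sl}_2$. The operator $a_{[1]}$ kills $C$, while $a_{[1]}\widehat T=\alpha a$ by (3). The modes of $a$ commute, so $a_{[1]}A_0=a_{[0]}A_1=0$. Hence $A_0\in C$.

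As a representation, $C\cong(\mathfrak{sl}_2\oplus S^2\mathfrak{sl}_2)\otimes\mathbb K$, and its invariants are $\mathbb KS$. Since $A_0$ reduces to $\frac12h^2+2ef$, it is a unit multiple of $S$.

### Step 4. The two anomalies

By (6) and (7), $k=-2$.

For $u\in V_1$ we have $L_1u\in\mathbb K\mathbf 1$ and $L_2u=0$. So (2) gives
$$[L_2,u_{(-1)}]=(\partial u)_{(2)}+3(L_0u)_{(1)}=(3L_0u-2u)_{(1)}.$$
Write $S=\sum_i(u_i)_{(-1)}u^i$ using dual bases. Since $L_0\equiv1\pmod\hbar$ on $V_1$,
$$L_2S=\hbar^2k\operatorname{tr}_{V_1}(3L_0-2)\,\mathbf 1=\hbar^2k\,(3+O(\hbar))\,\mathbf 1 .$$
By (7), $k=0$. This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

We use two results of [Ta].

1. The cohomology $H$ of $\mathbf{def}_{SK}$ is the $*$-Lie algebra of polyvector fields. Its Maurer–Cartan elements are the coisson brackets. The class of a first-order deformation is the first-order term of its $*$-bracket [Ta, §§2–3].
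2. A chain of perfect quasi-isomorphisms between $\mathbf{def}_{SK}$ and $H$ induces a bijection for every nilpotent $\mathcal D_X$-algebra $E$. It matches isomorphism classes of deformations of $SK$ over $E$ with isomorphism classes of $E$-linear coisson brackets that vanish modulo the maximal ideal [Ta, Theorem 4.2].

The bijections in (2) are induced by maps of Maurer–Cartan functors, so they are natural in $E$.

Suppose such a chain exists for $K=\mathcal D_X^{\,n}$. It induces an automorphism of $H$. Appending the inverse automorphism, we may assume that it induces the identity.

Let $t$ be the étale coordinate, shifted to vanish at some point of $X$. It identifies $SK$ with $\mathcal W_n\otimes\mathcal O_X$, so the bracket of $\mathcal W_n$ defines a coisson bracket $\pi$ on $SK$. Apply the bijections to $\hbar\pi$ over $E_N=\mathcal O_X[\hbar]/\hbar^N$, for $N\geq2$. We obtain chiral algebras $M_N$ with first-order bracket $\pi$. By naturality we can choose isomorphisms of deformations $M_{N+1}/\hbar^N\cong M_N$.

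Now use the standard dictionary between chiral and vertex algebras in a coordinate ([BD, §§3.5–3.6], [HL]). The sections of the left $\mathcal D_X$-module underlying $M_N$ form a vertex algebra over $\mathbb C[\hbar]/\hbar^N$. Its translation operator is $\partial_t$, and it contains $\mathcal O(X)$ as a central differential subalgebra.

Extend scalars along the Taylor expansion $\mathcal O(X)\to\mathbb C[[t]]$ and take the limit over $N$. The result is a quantization of $\mathcal W_n\otimes\mathbb C[[t]]$, contradicting Theorem 1. ∎

## 5. Proof of Theorem 3

### The Poisson structure

Take seventeen coordinates, each with a *charge* $(\chi,\chi')$.

| | $x,y,e,h,f$ | $p,q$ | $z$ | $a$ | $b$ | $u_1$ | $u_2$ | $u_3$ | $u_4$ | $w_1$ | $w_2$ | $s$ |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $\chi$ | 0 | 1 | 2 | 0 | 2 | 0 | 0 | 0 | 2 | 0 | 2 | 0 |
| $\chi'$ | 0 | 0 | 0 | 1 | −1 | 4 | 3 | 2 | −2 | 5 | 2 | 6 |

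Set $\{x,g\}=\chi(g)g$ and $\{y,g\}=\chi'(g)g$ for every coordinate $g$. Let $e,h,f$ have the brackets of $\mathfrak{sl}_2$. Up to skew-symmetry, the remaining nonzero brackets are
$$\{h,p\}=p,\quad\{h,q\}=-q,\quad\{e,q\}=p,\quad\{f,p\}=q,\quad\{p,q\}=z,$$
$$\{u_1,a\}=\{u_2,u_3\}=w_1,\quad\{u_2,b\}=\{u_1,u_4\}=w_2,\quad\{u_3,u_4\}=z,\tag{8}$$
$$\{a,b\}=P:=z\left(\tfrac12h^2+2ef\right)+hpq+eq^2-fp^2 .$$

The coordinates $e,h,f,p,q,z$ span the Lie algebra $\mathfrak j=\mathfrak{sl}_2\ltimes\mathrm{Heis}_3$. Direct calculation gives $\{e,P\}=\{f,P\}=\{p,P\}=0$, so $P$ is a Casimir of $\mathfrak j$.

The nine coordinates $a,b,u_i,w_i,s$ commute with $\mathfrak j$, and their mutual brackets commute with every coordinate except $x,y$. Hence the Jacobi identity holds for triples without $x,y$. It holds for the other triples because the bracket respects charges. This defines $Y$.

The obstruction comes from $x,\mathfrak j,a,b$. The other coordinates serve to exclude quantum corrections that might cancel it.

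Suppose that $V$ quantizes $\mathcal O(J_\infty Y)$. Apply Lemma 4, with $\epsilon=0$, to the $[0]$-mode of a lift of $x+\sqrt2\,y$. This grades $V$ by charge. Choose lifts of the coordinates with the correct charges. We denote them by the same letters and call them generators.

### Step 1. A filtration

The ordered monomials $g^1_{(-n_1)}\cdots g^r_{(-n_r)}\mathbf 1$, with $n_i\ge1$, form a topological basis of $V$. Give $\hbar^j$ times such a monomial *degree* $j+r$. Let $G^d$ be the closed span of the terms of degree at least $d$. We claim that
$$(G^d)_{(l)}G^{d'}\subset G^{d+d'},\quad\text{and hence}\quad(G^d)_{[m]}G^{d'}\subset G^{d+d'-1}.\tag{9}$$

Work modulo $\hbar^N$. On any given vector, a mode of a monomial with $r$ factors is a finite sum of products of $r$ modes of generators. So it suffices to show that each word
$$\hbar^jg^1_{(l_1)}\cdots g^r_{(l_r)}\mathbf 1,\qquad l_i\in\mathbb Z,$$
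lies in $G^{j+r}$.

The Poisson structure vanishes at the origin, so $g_{(m)}g'\in\hbar G^1$ for $m\ge0$. Exchanging two adjacent modes therefore changes a word by words with a higher power of $\hbar$ and no smaller degree. Such exchanges turn any word into an ordered monomial or zero. Descending induction on $j$ proves (9).

Thus $U=\bigoplus_d G^d/G^{d+1}$ is a vertex algebra over $\mathbb C[\hbar]$, with the ordered monomials as a basis. In $U$,
$$[g_\lambda g']=\{g,g'\}_{\rm lin}+\hbar\kappa_\lambda(g,g').$$
Here "lin" denotes the linear part, so $\{a,b\}_{\rm lin}=0$. By charge, the polynomial $\kappa_\lambda(g,g')\in\mathbb C[\lambda]$ vanishes unless $g,g'\in\{x,y,e,h,f\}$. On the span of these five elements, (4) says
$$\kappa_\lambda(u,[v,w])=\kappa_{\lambda+\mu}([u,v],w)+\kappa_\mu(v,[u,w]).$$

Taking $u=x$ shows that $\kappa_\lambda(x,\mathfrak{sl}_2)=0$. On $\mathfrak{sl}_2$, the form $\kappa_0$ is a Lie algebra $2$-cocycle. We remove it by adding multiples of $\hbar\mathbf 1$ to $e,h,f$. Setting $\lambda=0$ now shows that $\kappa_\mu$ is invariant, so it equals $k(\mu)(\,\cdot\,|\,\cdot\,)$. The identity becomes $k(\lambda+\mu)=k(\lambda)+k(\mu)$. Hence (5) holds in $U$ for some $k\in\mathbb C$.

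The elements $a,b,w_1,w_2$ span an ideal for the linear bracket, and $\kappa$ vanishes on it. Let $\bar U$ be the quotient of $U$ by the vertex ideal they generate. By the PBW theorem, the ordered monomials in the other thirteen generators form a $\mathbb C[\hbar]$-basis of $\bar U$.

### Step 2. First-order corrections to the action of $x$

Each of $z,a,b,u_i,w_i$ has nonzero charge and is the only generator of that charge. For such a generator $g$, there is therefore a polynomial $D_g$ with
$$[x_\lambda g]\equiv\big(\chi(g)+\hbar D_g(\lambda,\partial)\big)g\pmod{\hbar G^2}.\tag{10}$$
There is a similar expansion for $y$. Put
$$\varphi_g(\lambda)=D_g(\lambda,-\lambda),\qquad \mathcal N=\{F(\lambda+\partial)-F(\partial):F\text{ a polynomial}\}.$$
We claim that
$$\varphi_a+D_b-D_z\in\mathcal N.\tag{11}$$

Each of the five relations in (8) has the form $\{g,g'\}=g''$ with $\chi(g)=0$. Write
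$$[g_\mu g']\equiv(1+\hbar E(\mu,\partial))g''\pmod{\hbar G^2}.$$
Apply (4) to $x,g,g'$, with $\mu=0$, modulo $G^3$. This gives
$$D_{g''}-D_{g'}-\varphi_g=\chi(g')\big(E(0,\partial)-E(0,\lambda+\partial)\big).$$

For the two relations with $g''=w_1$, the right side vanishes. Setting $\partial=-\lambda$ gives
$$\varphi_{u_1}+\varphi_a=\varphi_{w_1}=\varphi_{u_2}+\varphi_{u_3}.$$
The other three relations give, modulo $\mathcal N$,
$$D_b+\varphi_{u_2}\equiv D_{w_2}\equiv D_{u_4}+\varphi_{u_1},\qquad D_z\equiv D_{u_4}+\varphi_{u_3}.$$
Hence $D_z-D_b\equiv\varphi_{u_3}+\varphi_{u_2}-\varphi_{u_1}=\varphi_a$, which proves (11).

### Step 3. The bracket of $a$ and $b$

Since $P$ is cubic, charge gives $[a_\mu b]\equiv\hbar\Gamma(\mu,\partial)z\pmod{G^3}$ for some polynomial $\Gamma$. Apply (4) modulo $G^3$.

- For $x,a,b$ it gives $\Gamma(\mu,\lambda+\partial)=\Gamma(\mu,\partial)$.
- For $y,a,b$ it gives $\Gamma(\lambda+\mu,\partial)=\Gamma(\mu,\partial)$.

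So $\Gamma$ is a constant $\gamma$. Put
$$B=a_{[0]}b-\hbar\gamma z\in G^3,$$
and let $\bar B$ be its image in the degree-three part of $\bar U$. We prove two properties:
$$[x_\lambda\bar B]-2\bar B\in\hbar^2\mathcal Nz,\tag{12}$$
$$g_{[m]}\bar B\in\hbar^2\bar U\qquad\text{for }g\in\{e,h,f,z,s,u_3\},\ m\ge0.\tag{13}$$

For (12), start from
$$[x_\lambda(a_{[0]}b)]=[[x_\lambda a]_\lambda b]+a_{[0]}[x_\lambda b]$$
and substitute (10). The remainders in (10) lie in $G^3$. Their brackets with $a$ or $b$ also lie in $G^3$, and they vanish in $\bar U$ because $a$ and $b$ do. Subtracting $\hbar\gamma[x_\lambda z]$, we obtain
$$[x_\lambda\bar B]-2\bar B=\hbar^2\gamma\,(\varphi_a+D_b-D_z)z.$$
Now (12) follows from (11).

For (13), each listed $g$ Poisson commutes with $a,b,z$. So $g_{[j]}a$, $g_{[j]}b$ and $g_{[j]}z$ lie in $\hbar V$. By (2) and (9), $g_{[m]}B=\hbar v$, where $v\in G^2$ reduces modulo $\hbar$ to a sum of Poisson products with $a$ or $b$.

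This reduction lies in the differential ideal generated by $a,b,w_1,w_2,P$. Since $P$ is cubic, each of its quadratic terms involves one of $a,b,w_1,w_2$. The image of $v$ in $\bar U$ is therefore divisible by $\hbar$, which proves (13).

### Step 4. The form of $\bar B$

We now work in $\bar U$. Put $M=\frac12(p_{(-1)}q+q_{(-1)}p)$ and
$$\widehat P=z_{(-1)}S+h_{(-1)}M+e_{(-1)}q_{(-1)}q-f_{(-1)}p_{(-1)}p .$$
This is an $\mathfrak{sl}_2$-invariant lift of $P$. By degree and charge,
$$\bar B=\widehat P+\hbar Q+\hbar^2F(\partial)z,$$
where $F$ is a polynomial and $Q$ is quadratic of charge $(2,0)$. Changing the ordering in $Q$ only changes $F$, so we may regard $Q$ as a differential polynomial. Ignoring derivatives, its possible terms are
$$pp,\quad pq,\quad qq,\quad zx,\quad zy,\quad ze,\quad zh,\quad zf,\quad u_3u_4 .$$

The generators $z,s,u_3$ commute with $\widehat P$. By (13), their linearized Poisson $\lambda$-brackets with $Q$ vanish. For $z$ this says
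$$\sum_j\frac{\partial Q}{\partial x^{(j)}}\,(\lambda+\partial)^jz=0.$$
Considering the highest power of $\lambda$ shows that $Q$ does not involve $x$. In the same way, the bracket with $s$ excludes $y$, and then the bracket with $u_3$ excludes $u_4$.

By (13) with $m=0$, $Q$ is also $\mathfrak{sl}_2$-invariant. We may therefore take it to be a linear combination of the elements
$$p_{(-i)}q_{(-j)}\mathbf 1-q_{(-i)}p_{(-j)}\mathbf 1,\qquad i>j\ge1 .$$

In particular, $\bar B$ lies in the subalgebra generated by $\mathfrak j$. Grade this subalgebra by conformal weight, with $g_{(-i)}$ of weight $i$ and $\hbar$ of weight $0$. The operators $x_{[m]}$ and $h_{[m]}$ preserve it and lower weight by $m$. The weight-three component of $\bar B$ is
$$B'=\widehat P+\hbar\theta\,\Omega+\hbar^2\rho\,\partial^2z,\qquad\Omega=p_{(-2)}q-q_{(-2)}p,$$
for some $\theta,\rho\in\mathbb C$.

The homogeneous quadratic part of $\mathcal N$ is spanned by $\lambda^2+2\lambda\partial$. Thus (12) and (13) give
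$$[x_\lambda B']-2B'\in\mathbb C\,\hbar^2(\lambda^2+2\lambda\partial)z,\qquad h_{[1]}B'\in\hbar^2\bar U.\tag{14}$$

### Step 5. The two anomalies

For $m\ge1$, formula (2) gives
$$x_{[m]}(p_{(-1)}q)=\delta_{m,1}\hbar z=-x_{[m]}(q_{(-1)}p).$$
Hence $x_{[m]}M=0$. The operator $x_{[m]}$ also kills $p_{(-1)}p$, $q_{(-1)}q$ and $z_{(-1)}S$, and it commutes with the modes of $\mathfrak{sl}_2$. So $x_{[m]}\widehat P=0$ for $m\geq1$.

Next, $x_{[1]}\Omega=\hbar\partial z$ and $x_{[2]}\Omega=2\hbar z$. It follows that
$$[x_\lambda B']-2B'=\hbar^2\big(\theta(\lambda^2+\lambda\partial)+2\rho(\lambda^2+2\lambda\partial)\big)z .$$
By (14), $\theta=0$.

Finally, (2) and (6) show that $h_{[1]}$ sends the four summands of $\widehat P$, taken with their signs, to
$$2\hbar(k+2)\,z_{(-1)}h,\qquad2\hbar kM+\hbar\,z_{(-1)}h,\qquad4\hbar M,\qquad4\hbar M .$$
Therefore
$$h_{[1]}B'=2\hbar\left(\left(k+\tfrac52\right)z_{(-1)}h+(k+4)M\right).$$
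The elements $z_{(-1)}h$ and $M$ are linearly independent modulo $\hbar$. So (14) forces both $k=-\frac52$ and $k=-4$. This contradiction shows that $\mathcal O(J_\infty Y)$ has no quantization.

### Strict chiral quantizations

A strict chiral quantization of $Y$ is a vertex algebra $W$ with $\operatorname{gr}_FW\cong\mathcal O(J_\infty Y)$ as PVAs, where $F$ is Li's filtration [Li05]. This filtration satisfies
$$(F^i)_{(l)}F^j\subset F^{i+j-l-1}\ \text{ for all }l,\qquad (F^i)_{(l)}F^j\subset F^{i+j-l}\ \text{ for }l\ge0.$$
Put $F^i=W$ for $i\le0$, and give $\bigoplus_{i\in\mathbb Z}\hbar^{-i}F^i$ the products $\hbar^{l+1}u_{(l)}v$. Its $\hbar$-adic completion is a quantization of $\operatorname{gr}_FW$. Hence no such $W$ exists, and Theorem 3 is proved. ∎
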